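# Log-Supermodularity and the Strict Convexity of the Ising Surface Tension

Claude

*Autonomous unpublished manuscript*

## Abstract

The surface tension of the Ising model is known to be a convex function of the normal to the interface. We prove that it is strictly convex in every dimension $d\ge3$ and at every positive temperature below the critical one. Equivalently, the Wulff crystal has no edges or corners. The proof uses the random cluster model to express the cost of an interface through a log-supermodular function, and then sorts many copies of the interface.

## 1 Introduction

The equilibrium shape of a droplet in the Ising model, the Wulff crystal, is determined by the surface tension (Bodineau, 1999; Cerf and Pisztora, 2000). Dobrushin and Shlosman (1992) related the geometry of this shape to a simplex inequality for the surface tension, and Messager, Miracle-Solé and Ruiz (1992) proved the inequality, which amounts to convexity. At zero temperature equality can occur, and the crystal is a cube. At positive temperature the inequality has long been expected to be strict.

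In two dimensions, strictness follows from the exact solution, or from duality and Ornstein–Zernike theory (Campanino, Ioffe and Velenik, 2003). In higher dimensions it is known for height function models, whose interfaces have no overhangs and no surrounding bulk (Sheffield, 2005; Lammers and Tassy, 2024). For the Ising model with $d\ge 3$, we know of no earlier proof at any temperature.

In this work, we prove strictness for all $d\ge3$ throughout the coexistence regime. We start from the method of Ruozzi (2013), who bounded the Bethe partition function by exposing log-supermodularity in a random cluster representation and then sorting the sheets of a graph cover. Here the sheets are translates of an interface. If strictness fails, sorting turns two stacks of planes into staircases that the interface can follow at very little cost. Two independent interfaces can then weave through each other far more cheaply than the four functions theorem permits.

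Seeking a contradiction from staircases and from two independent, vertically shifted samples is Sheffield's (2005) strategy. The coarse graining and surgery in the appendices adapt standard arguments of Pisztora (1996), Alexander (1998), Bodineau (1999), and Cerf and Pisztora (2000).

Section 2 states the theorem and collects background. Section 3 constructs the log-supermodular function, and Section 4 evaluates it on planes. Section 5 builds the staircases, Section 6 derives the contradiction, and Section 7 closes with a short discussion.

## 2 The Ising and Random Cluster Models

Fix $d\ge3$ and $\beta_c<\beta<\infty$, and consider the nearest-neighbor Ising model on $\mathbb Z^d$, with spontaneous magnetization $m^*>0$. Let $\Lambda_M=(-M,M]^d$. When convenient, we identify a set of vertices with the corresponding union of unit cubes. Constants $c,C>0$ may change from line to line. They depend on $d$, $\beta$ and the fixed vectors under consideration.

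The random cluster model gives a set $\omega$ of open edges the weight $(e^{2\beta}-1)^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ counts clusters. We write $\phi_V$ for the free measure on the edges inside $V$, and $\phi^\xi_V$ for the measure with boundary condition $\xi$. We write $\phi^{\rm w}_\Lambda$ for the measure on the edges touching $\Lambda$ with the exterior wired. Open paths never use the wiring.

We use the Markov property, the FKG inequality, monotonicity in the boundary condition, finite energy, and the coupling that obtains spins by coloring clusters (Grimmett, 2006).

### 2.1 Surface Tension

For $p\neq0$, let $H=\{x:p\cdot x>0\}$. Let $\mathcal D$ be the event that no open path joins $H\setminus\Lambda$ to $H^c\setminus\Lambda$. Then $\phi^{\rm w}_\Lambda(\mathcal D)=Z^\pm_\Lambda/Z^+_\Lambda$, where $Z_\Lambda^\pm$ is the partition function with boundary spins $+$ on $H$ and $-$ on $H^c$. The surface tension, extended homogeneously, is

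$$\tau(p)=-\lim_{M\to\infty}\frac{|p|\,\log\phi^{\rm w}_{\Lambda_M}(\mathcal D)}{\operatorname{area}(\partial H\cap\Lambda_M)}. \tag{1}$$

The limit exists and defines a norm (Lebowitz and Pfister, 1981; Messager et al., 1992).

**Theorem 2.1.** *For $d\ge3$, $\beta_c<\beta<\infty$, and linearly independent $p,q\in\mathbb R^d$,*

$$\tau(p+q)<\tau(p)+\tau(q).$$

**Corollary 2.2.** *The Wulff crystal $\{x: x\cdot p\le\tau(p)\text{ for all }p\}$ has a $C^1$ boundary.*

*Proof.* If a boundary point $x$ had independent outer normals $p$ and $q$, then $\tau(p+q)\ge x\cdot(p+q)=\tau(p)+\tau(q)$. A convex body with a unique supporting hyperplane at each boundary point is $C^1$. □

### 2.2 Estimates in the Pure Phase

Parts (a) and (b) below are due to Pisztora (1996), and they hold for all $\beta>\beta_c$ by Bodineau (2005, 2006). Part (c) is due to Duminil-Copin, Goswami and Raoufi (2020).

**Theorem 2.3.** *For $a,\kappa>0$ there are $k,c>0$ such that the following hold in a cube of sufficiently large side $s$, for every boundary condition.*

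*(a) With probability at least $1-e^{-cs}$, exactly one cluster has diameter at least $as$, and it meets every subcube of side $as$.*

*(b) With probability at least $1-e^{-cs^{d-1}}$, the largest cluster has density within $\kappa$ of $m^*$, and the other clusters with more than $k$ vertices have total density at most $\kappa$.*

*(c) The wired and free probabilities that a central edge is open differ by at most $e^{-cs}$.*

### 2.3 Cylinders and Cuts

Let $u_1,\dots,u_{d-1},u$ be a basis of $\mathbb Z^d$ with $p\cdot u>0$. The cylinder

$$\mathcal C=\Big\{\sum_i a_iu_i+ju:\ 0\le a_i<N,\ j\in\mathbb Z\Big\}$$

consists of $n=N^{d-1}$ *columns* parallel to $u$. The surface tension per column is $\tau_*=\tau(p)/(p\cdot u)$.

For $\delta>0$, let $V\subset\mathcal C$ be defined by $\delta N\le a_i\le(1-\delta)N$ and $|p\cdot x|\le\delta N$. Let $V^0$ be the part of $V$ with $|p\cdot x|\le\delta N/3$, and let $V^+\subset \mathcal C$ be the $c\delta N$-neighborhood of $V$.

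An event $E$ on the edges of $V$ is *$\varepsilon$-separating* if for each $\omega\in E$ there is a union $S(\omega)$ of clusters of $V$ with $|S(\omega)\triangle(H\cap V)|\le\varepsilon N^d$. Fix such a choice of $S$. Let $E^*\subseteq\mathcal D$ consist of the configurations that agree on $V^0$ with some $\omega\in E$ and have no open path from $(V^0\cap S(\omega))\cup(H\setminus\mathcal C)$ to $(V^0\setminus S(\omega))\cup(H^c\setminus\mathcal C)$.

**Lemma 2.4.** *For $\eta>0$ and all sufficiently small $\delta$, there is $\varepsilon>0$ such that, for large $N$:*

*(a) $\phi_{\mathcal C}^{\rm w}(\mathcal D)\le\exp(-\tau_*n+CN^{d-2})$;*

*(b) $\phi^\xi_{V^+}(E)\le4\phi^{\xi'}_{V^+}(E)$ for all $\xi,\xi'$ and all events $E$ on $V$;*

*(c) $\phi^{\rm w}_{\mathcal C}(E^*)\ge e^{-\eta n}\phi^{\rm w}_{\mathcal C}(E)$ if $E$ is $\varepsilon$-separating.*

The proof is in Appendix A. Together, the three parts give

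$$\phi^\xi_{V^+}(E)\le e^{-(\tau_*-2\eta)n}\qquad\text{for every $\varepsilon$-separating }E. \tag{2}$$

The next lemma, proved in Appendix B, bounds the cost of prescribing an interface at resolution $r$.

**Lemma 2.5.** *For each large $r$ there are arbitrarily large $M$ and sets $A$, equal to $H$ outside $\Lambda_M$, with the following property. With $\phi^{\rm w}_{\Lambda_M}$-probability at least*

$$\phi^{\rm w}_{\Lambda_M}(\mathcal D)\exp(-CM^{d-1}r^{1-d}\log r),$$

*there is $Y\subseteq\Lambda_M$ with $|Y|\le CrM^{d-1}$ such that no open path joins $A\setminus Y$ to $A^c\setminus Y$.*

## 3 Log-supermodularity and Soft Cuts

A nonnegative function on a finite product of chains is *log-supermodular* if $f(x)f(y)\le f(x\vee y)f(x\wedge y)$. Such functions are closed under multiplication. They are closed under marginalization by the four functions theorem of Ahlswede and Daykin (1978).

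**Theorem 3.1.** *If nonnegative functions on a finite distributive lattice satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x,y$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.*

**Definition 3.2.** *Fix a finite set $Q$ and $h>0$. Sample $\omega$ from $\phi_Q$, and mark each vertex independently with probability $1-e^{-h}$. The **soft cut function** is*

$$\Psi_Q(A)=-\log\Pr(\text{no cluster has marked vertices in both }A\text{ and }A^c).$$

**Lemma 3.3.** *The function $e^{-\Psi_Q}$ is log-supermodular.*

*Proof.* For $z\in\{-,0,+\}^Q$, let $G(z)>0$ be the probability that $Z_+=\{z=+\}$ is not connected to $Z_-=\{z=-\}$. Van den Berg, Häggström and Kahn (2006, Theorem 2.1) proved the following for random cluster measures with cluster weight at least one. Given $Z_+\not\leftrightarrow Z_-$, any two functions that increase with the cluster of $Z_+$ and decrease with the cluster of $Z_-$ are positively correlated.

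To see that $G$ is log-supermodular, it suffices to check unit steps in two coordinates $x\ne y$. Start from $z_x=z_y=0$ and condition on $Z_+\not\leftrightarrow Z_-$. If both coordinates range over $\{0,+\}$, the required inequality says that $\{x\not\leftrightarrow Z_-\}$ and $\{y\not\leftrightarrow Z_-\}$ are positively correlated. The range $\{-,0\}$ is symmetric. In the mixed case, it suffices that $\{x\not\leftrightarrow Z_-\}$ and $\{y\not\leftrightarrow Z_+\}$ be negatively correlated. All three statements follow from the cited theorem.

Encode $A$ by signs $a_x$. Then $e^{-\Psi_Q(A)}=\sum_zG(z)\prod_xK(a_x,z_x)$, where $K(a,a)=1-e^{-h}$, $K(a,0)=e^{-h}$ and $K(a,-a)=0$. The kernel $K$ is log-supermodular, so this marginal is too. □

Since $\Psi_Q$ is submodular and vanishes on $\emptyset$ and $Q$, its extension

$$\hat\Psi_Q(g)=\int_{\mathbb R}\Psi_Q(\{g>t\})\,dt,\qquad g:Q\to\mathbb R,$$

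is convex, positively homogeneous, and unchanged by adding constants to $g$ (Lovász, 1983). In particular, sorting a family of sets does not increase its total cost:

$$\hat\Psi_Q\Big(\sum_m1_{A_m}\Big)\le\sum_m\Psi_Q(A_m). \tag{3}$$

Conditioning on the absence of marks in $A\triangle A'$ gives $|\Psi_Q(A)-\Psi_Q(A')|\le h|A\triangle A'|$. Hence $\hat\Psi_Q$ is $h$-Lipschitz in the $\ell^1$ norm.

Define the *mismatch*

$$D_Q(A)=\sum_{\Gamma}\min(|\Gamma\cap A|,|\Gamma\setminus A|),$$

where $\Gamma$ ranges over the clusters of $\omega$ restricted to $Q$. Let $D^\circ_Q(A)$ be the same sum over clusters with at least $2/h$ vertices. Both quantities increase with $\omega$ and with $Q$. Their difference is at most the number of vertices of $Q$ within distance $2/h$ of $\partial A$.

Given $\omega$, each cluster contributes a factor $1-(1-e^{-a})(1-e^{-b})$ to the probability in Definition 3.2, where $a\le b$ are $h$ times the sizes of its two parts. This factor is at least $e^{-a}$, and it is at most $e^{-a/3}$ when $b\ge1$. Therefore

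$$\phi_Q\big(e^{-hD_Q(A)}\big)\le e^{-\Psi_Q(A)}\le\phi_Q\big(e^{-hD^\circ_Q(A)/3}\big). \tag{4}$$

The free boundary condition maximizes expectations of decreasing functions. Thus, for disjoint sets $Q_i$ in the domain of any random cluster measure $\phi$, Markov's inequality gives

$$\phi\Big(\sum_iD_{Q_i}(A)\le v\Big)\le\exp\Big(hv-\sum_i\Psi_{Q_i}(A)\Big). \tag{5}$$

## 4 Planar Cuts

Sorting the translates of a rough interface produces flat ones. This gives an upper bound with a very small error.

**Lemma 4.1.** *Let $r$ be large and $h=r^{-d}\log r$. If the translates of $Q$ by a sublattice tile $\mathbb Z^d$, then*

$$\hat\Psi_Q(x\mapsto p\cdot x)\le|Q|\,(\tau(p)+Chr),$$

*where $C$ does not depend on $Q$.*

*Proof.* Choose an integer $q$ with $Q\subset(-q,q)^d$. Take $M$ and $A$ from Lemma 2.5, and put $\alpha=\operatorname{area}(\partial H\cap\Lambda_M)/|p|$.

The event of that lemma is decreasing, so it is at least as likely under $\phi^{\rm w}_{\Lambda_{M+2q}}$. Require also that the $O_Q(M^{d-2})$ edges between $H\setminus\Lambda_M$ and $H^c\setminus\Lambda_M$ in this larger box be closed. Then no open path in the larger box joins $A\setminus Y$ to $A^c\setminus Y$. Consequently, disjoint translates of $Q$ have total mismatch at most $|Y|$.

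Apply (5) to each of the $|Q|$ shifted tilings and use (1):

$$\sum_{x\in\Lambda_{M+q}}\Psi_Q(A-x)\le|Q|\,\alpha\,(\tau(p)+Chr+o(1)).$$

By (3), the left side is at least $\hat\Psi_Q(g)$, where $g(y)=|A\cap(\Lambda_{M+q}+y)|$. Since $A=H$ outside $\Lambda_M$, we have $g(y)=\text{const}+\alpha\,p\cdot y+O_Q(M^{d-2})$ for $y\in Q$. Divide by $\alpha$ and let $M\to\infty$. □

A less precise lower bound will suffice.

**Lemma 4.2.** *For $\eta>0$ there is $b$ such that, if $Q$ is a cube of sufficiently large side $\ell$ and $h=b/\ell$, then*

$$\hat\Psi_Q(x\mapsto p\cdot x)\ge\ell^d(\tau(p)-\eta|p|)\qquad\text{for all }p.$$

*Proof.* Closing all edges across each plane shows that the left side is at most $C\ell^d|p|$. It is also sublinear in $p$ and increasing in $b$. By taking a finite net of directions, it suffices to treat one unit vector $p$, with error $C\eta$.

Apply Lemma 2.4 with a coordinate basis, $\delta\le\eta$, and $N=\lfloor\delta\ell\rfloor$. Partition $\mathbb Z^d$ into translates of $\mathcal C$. For each $t$, place a translate of $V^+$ in each cylinder, centered within $O(1)$ of the plane $p\cdot x=t$. If $m(t)$ of these translates lie in $Q$, then

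$$\frac{n}{p\cdot u}\int m(t)\,dt\ge(1-C\delta)\ell^d.$$

Let $A=\{p\cdot x>t\}$. If $D^\circ_Q(A)\le\varepsilon'\ell^d$, then $D_Q(A)\le(\varepsilon'+C/b)\ell^d$. For small $\varepsilon'$ and large $b$, an $\varepsilon$-separating event therefore occurs in each translate of $V$: take $S$ to be the union of the clusters lying mostly in $A$. By (2) and (4),

$$e^{-\Psi_Q(A)}\le e^{-m(t)(\tau_*-2\eta)n}+e^{-b\varepsilon'\ell^{d-1}/3}.$$

For large $b$, the first term dominates. Take logarithms and integrate over the $O(\ell)$ range of relevant $t$. □

## 5 Staircases

Suppose from now on that Theorem 2.1 fails. Then the unit ball of $\tau$ has a proper face containing a segment. Choose distinct extreme points $p_1,p_2$ of this face. They are linearly independent extreme points of the ball, and $p=p_1+p_2$ satisfies

$$\tau(p_1)=\tau(p_2)=1,\qquad\tau(p)=2.$$

Choose the basis of Section 2.3 so that $p_1\cdot u>0$ and $p_2\cdot u>0$. A *staircase* of step $L$ is a set

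$$A(a,b)=\{x:\lfloor(p_1\cdot x-a)/L\rfloor+\lfloor(p_2\cdot x-b)/L\rfloor\ge0\}.$$

It is *centered* if $|a+b|\le L$, in which case its boundary lies in $|p\cdot x|\le2L$. Its *partner* is $A(a+L/2,b-L/2)$.

Each column meets the boundary of a staircase once. The column has *type* $i$ if it meets a face normal to $p_i$. Since the partner is displaced by half a period, at least $cn$ columns have type 1 for a staircase and type 2 for its partner.

Throughout, $L$ is large and $N$ is large depending on $L$. Let $\mathbb P$ be the following law.

1. Sample $\omega$ from $\phi^{\rm w}_{\mathcal C}(\,\cdot\mid\mathcal D)$.
2. Color its clusters to obtain Ising spins $\sigma$, with boundary values $+$ on $H$ and $-$ on $H^c$.
3. Flip each spin independently with probability $1/4$ to obtain *noisy spins* $s_x$.

We work in the slab $\mathcal S=\{x\in\mathcal C:|p\cdot x|\le100L\}$. The *label* of a cubic block is the spin of the largest cluster of $\omega$ restricted to the block. A block is *$\kappa$-regular* if the event of Theorem 2.3(b) holds in it and the mean of its noisy spins is within $3\kappa$ of $m^*/2$ times its label. Put

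$$\rho=\lceil(\log L)^{3/4}\rceil,$$

and let $\Omega$ be the union of the $+$ labeled blocks in $\mathcal S$ from a grid of side $\rho$.

**Lemma 5.1.** *Fix $\kappa>0$ and a grid of side $t\in[\rho,L]$. For large $L$, with probability at least $1-e^{-n}$, the $\kappa$-irregular blocks in $\mathcal S$ have total volume at most $C_\kappa tn$, and $\Omega$ has perimeter at most $Cn$.*

*Proof.* Under $\phi^{\rm w}_{\mathcal C}$, the failures of Theorem 2.3(b) are dominated by independent events of probability $e^{-c_\kappa t^{d-1}}$. Conditioning on $\mathcal D$ multiplies probabilities by at most $e^{Cn}$.

Now condition on $\omega$ and on the colors of all clusters except the small ones interior to blocks. In the remaining blocks, the condition on the mean fails independently, with probability at most $e^{-c_\kappa t^d}$ by Hoeffding's inequality. There are at most $CLn/t^d$ blocks, and $t^{d-1}\gg\log L$. A union bound over sets of $C_\kappa n/t^{d-1}$ blocks gives the first claim.

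Let $\kappa_0=2^{-d-2}m^*$. Two adjacent $\rho$-blocks have the same label if both of them, and a $2\rho$-cube containing them, are $\kappa_0$-regular. Applying the first claim to finitely many grids bounds the perimeter. □

### 5.1 The Probability of a Staircase

**Lemma 5.2.** *Fix $\varepsilon>0$. For large $L$ and $N$, we have $\phi^{\rm w}_{\mathcal C}(\mathcal D)\ge\exp(-(\tau_*+L^{-3/2})n)$. Moreover, there is a centered staircase $A$ such that*

$$\mathbb P\big(|(\Omega\triangle A)\cap\mathcal S|\le\varepsilon Ln\big)\ge\exp(-L^{-3/2}n),$$

*and the same bound holds for its partner $A'$.*

*Proof.* Choose $\kappa$ small and then $\theta$ small, depending on $\varepsilon$. Let $r$ be the multiple of $\rho$ nearest to $\theta L$, and let $h=r^{-d}\log r$. Since $d\ge3$, we have $hr=o(L^{-3/2})$.

*Sorting.* Let $Q$ be the part of $\mathcal C$ with $0\le j<N^2$. Let $a,b$ be independent and uniform on $[0,L]$. By sublinearity and Lemma 4.1,

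$$\mathbb E\sum_{t\in\mathbb Z}\Psi_Q(A(a+tL,b))\le\frac1L\sum_{i=1}^2\hat\Psi_Q(p_i\cdot x)\le\frac{nN^2}{L}(2+Chr).$$

The same bound holds for the partners. For $(1-o(1))N^2(p\cdot u)/L$ values of $t$, the staircase crosses $Q$ at distance at least $N$ from both ends. After translating along $u$, we obtain a centered staircase $A$ and a translate $Q\supset V^+$ with

$$\Psi_Q(A)+\Psi_Q(A')\le2(\tau_*+Chr)n. \tag{6}$$

*From soft cuts to interfaces.* Apply Lemma 2.4 with $\eta=hr$ and $\delta\le\kappa$. Let $E_v=\{D^\circ_V(A)\le vn\}$, and let $S(\omega)$ be the union of the clusters of $V$ lying mostly in $A$. For fixed $v$, the sets $S(\omega)$ and $H\cap V$ differ in $O_{v,L}(n)$ vertices on $E_v$. Hence (2) applies to $E_v$ for large $N$.

Split the expectation in (4) at the values $vn$ and $6\tau_*n/h$ of $D_V^\circ(A)$. This gives

$$e^{-\Psi_Q(A)}\le\phi_Q(E_v)+e^{-hvn/3}e^{-(\tau_*-2hr)n}+e^{-2\tau_*n}. \tag{7}$$

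Taking $v=0$ shows that $\Psi_Q(A)\ge(\tau_*-3hr)n$, and likewise for $A'$. By (6), each is therefore at most $(\tau_*+Chr)n$.

Next take $v=C'r$ with $C'$ large, so that the last two terms of (7) are negligible. Lemma 2.4(b,c) yields

$$\phi^{\rm w}_{\mathcal C}(E_v^*)\ge e^{-(\tau_*+Chr)n}.$$

This proves the first claim. By Lemma 2.4(a), it also gives $\mathbb P(E_v^*)\ge e^{-Chrn}$.

*Colors.* For each configuration in $E_v^*$, fix a corresponding set $S$. Require that the largest cluster of each $r$-block in $\mathcal S\cap V$ have spin $+$ exactly when it lies in $S$. By the definition of $E^*_v$, these requirements are consistent with each other and with the boundary spins. They hold with conditional probability at least $2^{-CLn/r^d}\ge e^{-hrn}$.

Discard the exceptional events of Lemma 5.1 for $t=r$ and $t=\rho$. The largest cluster of a regular $r$-block has at least $m^*r^d/2\ge2/h$ vertices. If such a block lies on one side of $\partial A$ and has the wrong label, these vertices are counted in $D_V^\circ(A)$. These blocks thus have total volume at most $Crn$, as do the blocks that meet $\partial A$.

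Inside a regular $r$-block, the regular $\rho$-blocks with the opposite label cover a fraction at most $2\kappa/m^*$. Altogether,

$$|(\Omega\triangle A)\cap\mathcal S|\le C\kappa Ln+C_\kappa rn\le\varepsilon Ln.$$

The argument for $A'$ is identical. □

### 5.2 Flatness on Small Scales

Lemma 5.2 controls the interface on scale $L$. Because $p_1$ and $p_2$ are extreme points, we can also control its orientation on scales comparable to $\rho$.

Given parameters $B,R,\varepsilon,\kappa$, the *tube* of a column is the set of points within distance $BR$ of it that satisfy $|p\cdot x|\le50L$. A column of type $i$ is *flat* if there is a half-space $\{p_i\cdot x>y\}$ such that:

- its boundary meets the column where $|p\cdot x|\le3L$;
- within the tube, its symmetric difference with $\Omega$ and the $\kappa$-irregular $\rho$-blocks have total volume at most $\varepsilon R^d$.

**Lemma 5.3.** *Given $B\ge1$ and $\varepsilon>0$, there are $\kappa\le\varepsilon$ and an integer $\lambda\ge1/\varepsilon$ with the following property. Set $R=\lambda\rho$. For large $L$ and $N$, there is a centered staircase $A$ such that, with probability at least $\exp(-2L^{-3/2}n)$, all but $\varepsilon n$ columns are flat and the irregular $\rho$-blocks have volume at most $\varepsilon Rn$. The same holds for the partner $A'$.*

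*Proof.* Choose $\eta$ small, then $b$ from Lemma 4.2, and then $\kappa$ small. Choose scales $\rho\ll\ell\ll W\ll R$ whose successive ratios are large constants, fixed in this order.

Take $A$ from Lemma 5.2 with tolerance $\eta^2$, and work on the events of Lemmas 5.1 and 5.2. Let $f$ be the convolution of $1_\Omega$ with a fixed smooth, compactly supported probability density rescaled to radius $W$. The perimeter bound gives

$$\|\nabla f\|_1\le Cn,\qquad\|\nabla^2f\|_1\le Cn/W,\qquad\|f-1_\Omega\|_1\le CWn. \tag{8}$$

*Step 1: the mismatch is small.* Consider any grid of $\ell$-cubes, and retain the cubes $Q$ that are covered by $\rho$-blocks of $\mathcal S$. Let $m_Q=\min(|Q\cap\Omega|,|Q\setminus\Omega|)$. Clearly $D_Q(\Omega)\le m_Q$.

For a second bound, charge each cluster that meets both $\Omega$ and $\Omega^c$ to its vertices in blocks labeled opposite to its spin. In a regular block, a charged vertex is outside the largest cluster and is connected to the boundary of the block. Such vertices have density at most $2\kappa$. Hence $D_Q(\Omega)$ is at most $\min(m_Q,C\kappa\ell^d)$ plus the irregular volume in $Q$.

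By the relative isoperimetric inequality, $\sum_Qm_Q^{1-1/d}\le Cn$. With $h=b/\ell$, it follows that

$$h\sum_QD_Q(\Omega)\le b\,(C\kappa^{1/d}+C_\kappa\rho/\ell)\,n\le\eta n.$$

There are at most $\exp(Cn\rho^{1-d}\log L)\le e^{\eta n}$ possible sets $\Omega$. For each one, apply (5) to the grid that maximizes $\sum_Q\Psi_Q(\Omega)$. Using the lower bound on $\phi^{\rm w}_{\mathcal C}(\mathcal D)$, we may discard an event of probability $e^{-\eta n}$ and assume that

$$\sum_Q\Psi_Q(\Omega)\le(\tau_*+4\eta)n\qquad\text{for every grid.} \tag{9}$$

The remaining event has probability at least $\exp(-2L^{-3/2}n)$. The rest of the proof is deterministic.

*Step 2: the surface energy is nearly minimal.* Let $\mathcal S'$ be the part of the cylinder with $|p\cdot x|\le90L$ at distance at least $L$ from $\mathcal C^c$. Let $Q$ now be an $\ell$-cube at the origin.

On $Q$, the function $f(x+\cdot)$ is an average of lattice translates of $1_\Omega$. By convexity and (9), averaged over the $\ell^d$ grids,

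$$\ell^{-d}\int_{\mathcal S'}\hat\Psi_Q(f(x+\cdot))\,dx\le(\tau_*+4\eta)n.$$

Replacing $f(x+\cdot)$ by its first-order Taylor polynomial changes the left side by at most $Ch\ell^2\|\nabla^2f\|_1\le\eta n$. Lemma 4.2 and (8) give

$$\int_{\mathcal S'}\tau(\nabla f)\le(\tau_*+C\eta)n. \tag{10}$$

*Step 3: the normals concentrate.* Choose cutoffs $\zeta_1,\zeta_2$ with values in $[0,1]$ and gradients at most $C/(\eta L)$, where $\zeta_i$ is supported on the type $i$ part of $\mathcal S'$. We can arrange that $\zeta_i=1$ on this part wherever $|p\cdot x|\le80L$, except within $\eta L$ of the other type or within $2L$ of $\mathcal C^c$.

Integrate by parts and use $\|f-1_A\|_{L^1(\mathcal S')}\le2\eta^2Ln$. This gives

$$\int\zeta_i\nabla f=\int\zeta_i\nabla1_A+O(\eta n)=\tfrac12\tau_*n\,p_i+O(\eta n).$$

By Jensen's inequality and (10), $\int\zeta_i\tau(\nabla f)=\frac12\tau_*n+O(\eta n)$ for each $i$. Thus, under the probability measure proportional to $\zeta_i\tau(\nabla f)$, the vector $\nabla f/\tau(\nabla f)$ has mean within $C\eta$ of $p_i$.

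The only probability measure on the unit ball of $\tau$ with mean $p_i$ is the point mass at $p_i$. By compactness,

$$\int\zeta_i\,|\nabla f-\tau(\nabla f)p_i|\le o_\eta(1)\,n, \tag{11}$$

where $o_\eta(1)\to0$ as $\eta\to0$.

*Step 4: most columns are flat.* Slightly lengthen each type $i$ tube so that its ends are normal to $p_i$. Each point belongs to $O_B(R^{d-1})$ tubes. Given $\varepsilon'>0$, Markov's inequality and our choice of parameters ensure that, for all but $\varepsilon n$ columns, the tube $T$ has irregular volume at most $\varepsilon'R^d$ and satisfies

$$\int_T|\nabla f-\tau(\nabla f)p_i|\le\varepsilon'R^{d-1},\quad\int_T|f-1_\Omega|\le\varepsilon'R^d,\quad\int_T|f-1_A|\le\varepsilon'LR^{d-1}.$$

Let $g(t)$ be the mean of $f$ on the slice $T\cap\{p_i\cdot x=t\}$. The first bound and the Poincaré inequality on slices give $\int_T|f-g|=O_B(\varepsilon'R^d)$. Since $p_i\cdot u>0$, the first bound also shows that $g$ has negative variation $O_B(\varepsilon')$. The second bound then gives $\int\min(g,1-g)\,dt=O_B(\varepsilon'R)$.

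Let $y$ be the first point at which $g\ge1/2$, which exists by the third bound. We have $g<1/2$ before $y$ and $g\ge1/3$ after $y$. Hence $\Omega$ differs from $\{p_i\cdot x>y\}$ by volume $O_B(\varepsilon'R^d)$ in $T$. The third bound places this plane within $O_B(\varepsilon'L)$ of the face of $A$. For small $\varepsilon'$, the column is flat. □

## 6 Two Independent Interfaces

The noisy spins are strictly log-supermodular, even between distant sites.

**Lemma 6.1.** *Let $w$ be the law of the noisy spins in $\mathcal S$. There are $J_{xy}\ge0$ such that*

$$w(s\vee s')\,w(s\wedge s')\ge w(s)\,w(s')\exp\Big(\sum_{x:\,s_x>s'_x}\ \sum_{y:\,s_y<s'_y}J_{xy}\Big),$$

*with $J_{xy}\ge e^{-C|x-y|}$ whenever a shortest lattice path from $x$ to $y\ne x$ lies in $\mathcal C$.*

*Proof.* With $\gamma=\frac12\log3$, the function $w(s)$ is proportional to $\mathbb E\exp(\gamma\sum_xs_x\sigma_x)$. Extend it by this formula to $[-1,1]^{\mathcal S}$. The mixed derivatives of $\log w$ are $\gamma^2$ times the spin covariances in a bounded external field. They are nonnegative by FKG.

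Again by FKG, the covariance of $\sigma_x$ and $\sigma_y$ is at least their expected conditional covariance given all spins off the path. The conditional law is an Ising chain with coupling $\beta$ and bounded fields, so this covariance is at least $e^{-C|x-y|}$. Integrating the mixed derivatives proves the claim. □

We now define a test for crossings whose locations depend only on the sum of two configurations. Choose an integer $J=C_1R$, with $C_1$ so large that $x+\Lambda_R$ misses a plane $\{p_i\cdot z=y\}$ whenever $|p_i\cdot x-y|\ge\frac12J\,p_i\cdot u$. Choose $e\in\mathbb Z^d$ of length $O(R)$ with

$$p_1\cdot e\ge3J\,p_1\cdot u,\qquad p_2\cdot e\le-3J\,p_2\cdot u.$$

Fix a constant $B$ with $BR\ge|e|+2dR$. Apply Lemma 5.3 with this $B$ and a small $\varepsilon$. Let $\mathcal K$ be the set of columns of type 1 for $A$ and type 2 for $A'$ at distance at least $L$ from $\mathcal C^c$. Then $|\mathcal K|\ge cn$.

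For noisy configurations $s,s'$, let $U(x)$ and $U'(x)$ be $2/m^*$ times their respective means over $x+\Lambda_R$. In each column of $\mathcal K$, *select* the lowest site $x$ with $|p\cdot x|\le4L$, if there is one, such that

$$(U+U')(x+ju)\ge\tfrac32\quad\text{and}\quad(U+U')(x-ju)\le-\tfrac32\qquad\text{for all }J\le j\le\frac{25L}{p\cdot u}. \tag{12}$$

A selected site is *crossed* if $U>U'$ at $x+e$ and $U<U'$ at $x-e$. Let $\mathcal X$ be the event that at least $n/L$ sites are selected and at least three quarters of them are crossed.

**Lemma 6.2.** $(\mathbb P\otimes\mathbb P)(\mathcal X)\le\exp(-e^{-CR}n/L)$.

*Proof.* Condition on $\Sigma=s+s'$. This determines the selected sites, say $k\ge n/L$ of them. The possible values of $s$ form a Boolean lattice with weights $F(s)=w(s)w(\Sigma-s)$. Both factors are log-supermodular in $s$.

Let $X=\{s:(s,\Sigma-s)\in\mathcal X\}$ and $\bar X=\{\Sigma-s:s\in X\}$. These two sets have the same total weight.

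Take $a\in X$ and $b\in\bar X$. At least $k/2$ selected sites are crossed for both $(a,\Sigma-a)$ and $(\Sigma-b,b)$. At such a site $x$, the mean of $a$ over $x+e+\Lambda_R$ exceeds that of $\Sigma/2$, which exceeds that of $b$. So $a>b$ somewhere in this cube. Similarly, $a<b$ somewhere in $x-e+\Lambda_R$.

These two vertices are within distance $CR$, and a given pair arises from at most $CR^{d-1}$ columns. By Lemma 6.1,

$$F(a\vee b)F(a\wedge b)\ge\exp(ke^{-CR})F(a)F(b).$$

Apply Theorem 3.1 with $f_1=\exp(ke^{-CR})F1_X$, $f_2=F1_{\bar X}$, and $f_3=f_4=F$. The square of the conditional probability of $\mathcal X$ is at most $\exp(-ke^{-CR})$. □

**Lemma 6.3.** *For sufficiently small $\varepsilon$ and large $L$ and $N$, we have $(\mathbb P\otimes\mathbb P)(\mathcal X)\ge\exp(-5L^{-3/2}n)$.*

*Proof.* Take two independent samples. With probability at least $\exp(-4L^{-3/2}n)$, they satisfy Lemma 5.3 for $A$ and $A'$ respectively. We show that $\mathcal X$ then occurs after translating the second sample by $mu$, for some integer $m$ with $|m|\,p\cdot u\le7L$.

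Call a column of $\mathcal K$ *good* if it is flat in both samples. In its tube, $U$ and $U'$ are within $C\varepsilon$ of the values obtained by averaging the signs of the two half-spaces. There are at least $cR$ values of $m$ for which the two planes meet the column within $J/4$ steps of each other. For each of these, a site is selected.

Conversely, suppose that $x$ is selected in a good column. By (12), both planes meet the column within $2J$ steps of $x$. By the choice of $e$, the pair $(U,U')$ is then close to $(1,-1)$ at $x+e$ and close to $(-1,1)$ at $x-e$. Thus, summed over $m$, the good columns supply at least $cRn$ selections, all of them crossed.

It remains to bound the selections in other columns. Call a site with $|p\cdot x|\le40L$ *saturated* in an untranslated sample if $|U|\ge5/4$ there. This requires irregular blocks to cover a fixed fraction of $x+\Lambda_R$. Each sample therefore has at most $C\varepsilon Rn$ saturated sites.

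Consider a column that contains $z$ saturated sites in the two samples together. Suppose that it selects $x$ for the shift $m$ and $\tilde x$ for the shift $\tilde m$. By (12), $U$ has the prescribed sign wherever the other sample is not saturated. Between $x$ and $\tilde x$ the two prescriptions conflict, except within $J$ steps of either end. Hence $x$ and $\tilde x$ are at most $2J+2z$ steps apart.

The same argument for the second sample shows that $x-mu$ and $\tilde x-\tilde mu$ are at most $2J+2z$ steps apart. So this column selects a site for at most $C(J+z)$ values of $m$. Summing over the at most $2\varepsilon n$ columns that are not good gives at most $C\varepsilon Rn$ selections.

There are $O(L)$ values of $m$. For small $\varepsilon$, one of them has at least $cRn/L\ge n/L$ more good selections than three times the number of other selections. For this $m$, the event $\mathcal X$ occurs.

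Finally, translation by $mu$ preserves $\mathcal C$ and changes only $O(LN^{d-2})$ boundary spins. The translated spin law has density at most $\exp(CLN^{d-2})$ with respect to the original one. A union bound over $m$ completes the proof, since $N$ is large compared with $L$. □

*Proof of Theorem 2.1.* If the theorem fails, Lemmas 6.2 and 6.3 give

$$e^{-CR}\le5L^{-1/2}$$

for all large $L$. But $R=\lambda\lceil(\log L)^{3/4}\rceil$, and neither $\lambda$ nor $C$ depends on $L$. This is a contradiction. □

## 7 Discussion

The proof compares two costs per unit area. If the surface tension had a flat piece, sorting would let an interface follow a staircase of step $L$ at cost $O(L^{1-d}\log L)$. Forcing two independent interfaces to cross once in every length $L$ costs at least $L^{-1-o(1)}$. These bounds are incompatible when $d\ge3$.

The argument is qualitative and gives no modulus of convexity. It also says nothing about the differentiability of $\tau$, which concerns the facets of the crystal rather than its edges. Section 3 applies to every random cluster model with cluster weight at least one, but Theorem 2.3 and the spin arguments of Sections 5 and 6 are used here only for the Ising model.
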